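\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[An extremal types theorem for random matrices]{An extremal types theorem for edge gap probabilities in random matrix theory, for all $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest eigenvalue of the classical random matrix ensembles has two scaling limits, the soft edge and the hard edge. It is shown, for every $\beta>0$, that an arbitrary fixed weight produces no others. If the largest eigenvalue has a nondegenerate limit law on a microscopic scale, and the normalizing constants change slowly with the matrix size, then that law is the Tracy--Widom law or a hard edge law, and all the extreme eigenvalues converge to the corresponding point process. No regularity of the weight is assumed. For log-concave weights, a condition of von Mises type is shown to imply the soft edge limit.
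\end{abstract}

\maketitle

\section{Introduction}

In 1928 Fisher and Tippett found that the maximum of $N$ independent, identically distributed variables can have only three types of limit law, whatever the common distribution may be \cite{FT,Gn}. In random matrix theory the role of an independent sample is played by the ensemble
\begin{equation}\label{ens}
\PP_N^\mu(dx)=\frac1{Z_N(\mu)}\prod_{1\le i<j\le N}(x_i-x_j)_+^\beta\prod_{j=1}^N\mu(dx_j).
\end{equation}
Here $\beta>0$ and $t_+=\max(t,0)$, so that $x_1>\dots>x_N$. The weight $\mu$ is a positive measure on $\R$ with finite moments. The values $\beta=1,2,4$ correspond to orthogonal, unitary and symplectic symmetry. The distribution function of the largest eigenvalue,
$$
F_N(s)=\PP_N^\mu(x_1\le s),
$$
is the gap probability for the interval $(s,\infty)$.

Two limits are classical. For the Gaussian weight $e^{-\beta x^2/4}dx$, the points $N^{1/6}(x_j-2\sqrt N)$ converge in law to an infinite sequence, the \emph{soft edge} or $\mathrm{Airy}_\beta$ process \cite{RRV}. Its largest point has the Tracy--Widom law. For the Laguerre weight $|x|^\gamma e^{\beta x/2}dx$ on $x<0$, with $\gamma>-1$, the points $4Nx_j$ converge to the \emph{hard edge} or $\mathrm{Bessel}_{\beta,\gamma}$ process \cite{RR}. Convergence of sequences of points always refers to finite dimensional distributions.

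For $\beta=1,2,4$ the limiting gap probabilities are respectively
\begin{equation}\label{dets}
D_-,\qquad D_-D_+,\qquad \tfrac12(D_-+D_+),\qquad\text{with }D_\pm=\det(\mathbb I\pm\mathcal V),
\end{equation}
up to an affine change of $s$ \cite{TWa,TWb,Sa,FS,DF}. At the soft edge $\mathcal V$ has kernel $\mathrm{Ai}(x+y+s)$ on $(0,\infty)$. At the hard edge $s<0$, and $\mathcal V$ has kernel $\frac12\sqrt{|s|}\,J_a(\sqrt{|s|xy})$ on $(0,1)$, where $a=2\gamma+1$, $\gamma$, $\gamma-1$ in the three cases, provided $a>-1$. Desrosiers and Forrester \cite{DF} showed that at both edges $D_\pm$ are Painlev\'e $\tau$-functions.

The interest of these formulas rests on the expectation that they apply to general weights. The soft edge limit has been proved for polynomial potentials when $\beta=1,2,4$ \cite{DG}, and for classes of exponential weights when $\beta=2$ \cite{LL}. For other $\beta$ it is known for weights $e^{-NV}$ with $V$ smooth and noncritical \cite{BEY,KRV,BFG}. If the weight is allowed to depend on $N$, further laws occur \cite{CIK}. All these results start from regularity of the weight. In the converse direction, for $\beta=2$ and scaling about a fixed point, Eichinger, Luki\'c and Woracek \cite{ELW} have characterized Bessel limits of the Christoffel--Darboux kernel by regular variation of the weight.

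Our aim is to answer the question of Fisher and Tippett for (\ref{ens}), for every $\beta$. Suppose that, for some $a_N>0$ and $b_N\in\R$,
\begin{equation}\label{conv}
(x_1-b_N)/a_N\ \text{ converges in law to a nondegenerate law }F.
\end{equation}
We ask that one more eigenvalue should not alter the normalization,
\begin{equation}\label{slow}
a_{N+1}/a_N\to1,\qquad (b_{N+1}-b_N)/a_N\to0 ,
\end{equation}
as is automatically the case for independent samples. We also ask that the scale be microscopic,
\begin{equation}\label{micro}
a_N/(1+|b_N|)\to0 .
\end{equation}
Write $x^*\le\infty$ for the right endpoint of the support of $\mu$.

\begin{theorem}\label{T1}
Let $\beta>0$, and let $\mu$ be any positive measure with infinite support and finite moments. Assume \eqref{conv}, \eqref{slow} and \eqref{micro}. Then one of the following holds.
\begin{enumerate}
\item[(i)] The points $(x_j-b_N)/a_N$ converge in law to an increasing affine image of $\mathrm{Airy}_\beta$.
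\item[(ii)] One has $x^*<\infty$, the function $x\mapsto\mu([x^*-x,x^*])$ is regularly varying at $0$ with some index $\gamma+1>0$, and the points $(x_j-b_N)/a_N$ converge in law to an increasing affine image of $\mathrm{Bessel}_{\beta,\gamma}$.
\end{enumerate}
If $\mu$ is even, or if its support is bounded below, then \eqref{micro} follows from the other two assumptions.
\end{theorem}

\begin{cor}
Under these assumptions $F$ is, up to location and scale, the Tracy--Widom law or a hard edge law. For $\beta=1,2,4$ it is therefore given by \eqref{dets}, apart from the hard edges with $\beta=4$, $\gamma\le0$, which lie outside the range of that formula.
\end{cor}

The weight may be discrete or singular, the eigenvalues need have no limiting density, and only the largest eigenvalue is assumed to converge. Neither (\ref{slow}) nor, in general, (\ref{micro}) can be omitted; without (\ref{slow}) every probability law is a limit (Section \ref{S6}).

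Theorem \ref{T1} does not say when a limit exists. We do not determine the full domain of attraction of the soft edge, but the method gives the following sufficient condition.

\begin{theorem}\label{T2}
Let $\beta>0$ and let $\mu=e^{-V}dx$ be a finite measure on an open interval, with $V$ convex. Suppose that near $x^*$ the function $V$ is $C^2$ with $V''>0$, and that
\begin{equation}\label{vm}
V''\big(x+t\,V''(x)^{-1/2}\big)\big/V''(x)\to1\qquad(x\uparrow x^*)
\end{equation}
locally uniformly in $t\in\R$. Let $b_N$ and $a_N$ be the mean and standard deviation of $x_1$. Then the points $(x_j-b_N)/a_N$ converge in law to $\mathrm{Airy}_\beta$, normalized so that its largest point has mean $0$ and variance $1$.
\end{theorem}

Condition (\ref{vm}), which includes the requirement that its left side be defined, is taken from the theory of densities with Gaussian tails \cite{BKR}. It holds for $V=|x|^\alpha$ with $\alpha>1$, for $V=\cosh x$ and $V=e^{x^2}$, and for $V=(1-x^2)^{-\alpha}$ on $(-1,1)$ with $\alpha>0$.

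For general $\beta$ there is no kernel to work with, and we use monotonicity instead. Section \ref{S2} gives a formula for the law of $x_1$ with an error bound that is uniform over all weights. Section \ref{S3} shows that increasing $N$ acts on $F$ by translation or by contraction. In the first case (Section \ref{S4}), we read the weight near the edge from the right tail of the largest eigenvalue of a \emph{smaller} matrix. This forces the effective potential to be a polynomial of degree at most two, which leaves either the soft edge or a finite Gaussian cluster. The cluster is then excluded. The second case gives the hard edge (Section \ref{S5}).

Several of the tools are known. Positive association and log-concavity of (\ref{ens}) are discussed in \cite{BKM}, and comparisons like those of Lemma \ref{Lmon} are used in \cite{LG}. Comparing conditional laws given the distant points is the strategy of \cite{BEY}. See \cite{MS} for its use at the hard edge with $\beta=2$, and \cite{DHLM,As,CL} for the Gibbs description of the bulk. The moment argument leading to (\ref{local}) is that of \cite{BMP}. That loop equations determine $\mathrm{Airy}_\beta$ is proved in \cite{BH} for rational $\beta$ and in \cite{LE} for all $\beta$. Here the Gibbs property is also available, and we make that identification by a short direct argument.

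\section{Comparison inequalities}\label{S2}

Put $x_j=-\infty$ for $j>N$, and let $n(y)=\#\{j:x_j>y\}$. We write $\PP\preceq\PP'$ for stochastic order with respect to the coordinatewise order. Set
$$
\mu_s(dx)=(s-x)_+^\beta\,\mu(dx).
$$
Given $x_1=s$, the other points have law $\PP_{N-1}^{\mu_s}$. Whenever $F_N(u)>0$, define for $\sigma>u$
$$
M_{N,u}(y)=\E[\,n(y)\mid x_1\le u\,],\qquad
m_{N,u}(\sigma)=\int\frac{M_{N,u}(y)}{(\sigma-y)^2}\,dy .
$$
Thus $m_{N,u}(\sigma)$ is the conditional mean of $\sum_j(\sigma-x_j)^{-1}$. We refer to $u$ as the \emph{wall}.

\begin{lemma}\label{Lmon}
Whenever the ensembles involved are defined, the following hold.
\begin{enumerate}
\item[(a)] If $g\ge0$ is nondecreasing then $\PP_N^\mu\preceq\PP_N^{g\mu}$. The order is reversed if $g$ is nonincreasing.
\item[(b)] The $N$ largest points of $\PP_{N+1}^\mu$ dominate $\PP_N^\mu$.
\item[(c)] If $\mu$ is supported in $(-\infty,u]$ and $s>u$, the mean counting functions satisfy
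$M_N^\mu-1\le M_{N-1}^{\mu_s}\le M_N^{\mu_s}\le M_N^\mu$.
\end{enumerate}
In particular $M_{N,u}$ is nondecreasing in $N$ and in $u$.
\end{lemma}

\begin{proof}
Since $t_+^\beta$ is log-concave, the density $\rho$ of (\ref{ens}) with respect to $\mu^{\otimes N}$ satisfies $\rho(x\vee y)\rho(x\wedge y)\ge\rho(x)\rho(y)$. By the FKG inequality \cite{KR}, nondecreasing functions are then nonnegatively correlated. The laws in (a) and (b) are obtained from $\PP_N^\mu$ by multiplying by the monotone functions $\prod_jg(x_j)$ and $\int\prod_j(x_j-y)_+^\beta\mu(dy)$. This proves both parts. For (c), condition on $x_1=v$. By (a), $\PP_{N-1}^{\mu_v}\preceq\PP_{N-1}^{\mu_s}$, which gives the first inequality. The other two are (b) and (a).
\end{proof}

It follows that the force exerted by distant points hardly fluctuates, whatever the weight.

\begin{lemma}\label{Lconc}
Let $u_0\le u$, $F_N(u_0)\ge c>0$ and $d>0$. Suppose $|\omega(y)|\le d/(u+d-y)^2$ for $y\le u$. Then, with $C$ depending only on $\beta$ and $c$,
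$$
\E\Big[\exp\Big(\beta\Big|\int\omega\,(n-M_{N,u_0})\,dy\Big|\Big)\,\Big|\,x_1\le u\Big]\le C .
$$
In particular $|m_{N,u}(\sigma)-m_{N,u_0}(\sigma)|\le C/(\sigma-u)$.
\end{lemma}

\begin{proof}
We may suppose $\mu$ is supported in $(-\infty,u]$. Let $\phi(x)=\int_{-\infty}^x\omega$ and $X=\sum_j\phi(x_j)=\int\omega n$. With $\sigma=u+d$ we have $|\phi'(x)|\le1/(\sigma-x)$. By Lemma \ref{Lmon}(a), for $|\theta|\le1$ the ensemble with weight $e^{\beta\theta\phi}\mu$ lies between those with weights $(\sigma-x)^{\pm\beta}\mu$. By Lemma \ref{Lmon}(c) its mean counting function is within $1$ of $M_N^\mu$. As $\int_{-\infty}^u|\omega|\le1$, the mean of $X$ in this ensemble is within $1$ of $\E X$. Integrating in $\theta$ gives $\E e^{\pm\beta(X-\E X)}\le e^\beta$. Finally, Jensen's inequality shows that $\E[X\mid x_1\le u_0]$ is within $\beta^{-1}\log(2e^\beta/c)$ of $\E X$.
\end{proof}

The law of the largest eigenvalue is
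$$
p_N(ds)=G_N(s)\,\mu(ds),\qquad G_N(s)=Z_{N-1}(\mu_s)/Z_N(\mu).
$$

\begin{lemma}\label{Ltop}
If $F_N(u)>0$ and $u<s<s'$, then
$$
\Big|\log\frac{G_N(s')}{G_N(s)}-\beta\int_s^{s'}m_{N,u}(\sigma)\,d\sigma\Big|
\le\beta\log\frac{s'-u}{s-u}+\log\frac1{F_N(u)} .
$$
\end{lemma}

\begin{proof}
By Lemma \ref{Lmon}(a),(b),
$$
F_N(u)\le\PP_{N-1}^{\mu_\sigma}(x_1\le u)=\frac{Z_{N-1}(\one_{x\le u}\,\mu_\sigma)}{Z_{N-1}(\mu_\sigma)}\le1 .
$$
The logarithmic derivative of the numerator is $\beta$ times the mean of $\sum_j(\sigma-x_j)^{-1}$ in the corresponding ensemble. By Lemma \ref{Lmon}(c), that mean is within $1/(\sigma-u)$ of $m_{N,u}(\sigma)$.
\end{proof}

\begin{lemma}\label{Ltwo}
Let $N\le N'$. The ratio $\Lambda=G_{N'}/G_N=dp_{N'}/dp_N$ is nondecreasing on the half line where $G_N>0$. Let $u\le u'$ with $F_N(u)F_{N'}(u')>0$, and put $h=m_{N',u'}-m_{N,u}$. Then $h$ is nonnegative and nonincreasing on $(u',\infty)$. For $u'<s<s'$ one has $\Lambda(s)\ge F_{N'}(u')$ and
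\begin{equation}\label{two}
\Big|\log\frac{\Lambda(s')}{\Lambda(s)}-\beta\int_s^{s'}h\Big|
\le2\beta\log\frac{s'-u'}{s-u'}+\log\frac1{F_N(u)F_{N'}(u')} .
\end{equation}
If also $v>u'$ and $F_N(u)$, $F_{N'}(u')$, $1-F_N(v)$ are at least $c>0$, then $h(s)$ and $\Lambda(s)$ are bounded by a constant depending only on $\beta$, $c$ and, continuously, on $v-u'$ and $s-u'$.
\end{lemma}

\begin{proof}
The ratio $Z_N(\mu_s)/Z_{N-1}(\mu_s)$ is the mean of $\int\prod_j(x_j-y)_+^\beta\mu_s(dy)$ under $\PP_{N-1}^{\mu_s}$. This function is nondecreasing in $s$ and in the $x_j$, and the law increases with $s$. Hence $\Lambda$ is nondecreasing. Consequently $F_{N'}(u')\le\Lambda(s)$ and $\Lambda(v)(1-F_N(v))\le1$.

Lemma \ref{Ltop} gives (\ref{two}). Using it on the interval from $(u'+v)/2$ to $v$ bounds $h(v)$. Since $h(\sigma)$ is the integral of $(\sigma-y)^{-2}$ against a nonnegative function supported in $y\le u'$, this bounds $h$ at every other point. Then (\ref{two}) bounds $\Lambda$.
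\end{proof}

\section{The normalizing constants}\label{S3}

We now assume (\ref{conv}) and (\ref{slow}). Let $(\ell,r)$ be the interior of the convex hull of the support of $F$. We use the same letter for a law and its distribution function. By the \emph{coordinates of $N$} we mean the variable $(x-b_N)/a_N$. Replacing $b_N$ by $b_N+\tau a_N$ translates $F$ and preserves all the assumptions.

\begin{lemma}\label{Lmicro}
If $\mu$ is even or has support bounded below, then \eqref{micro} holds. Whenever \eqref{micro} holds, $b_N\to x^*$.
\end{lemma}

\begin{proof}
Suppose $a_N\ge c(1+|b_N|)$ along a subsequence. By (\ref{slow}) there are $N'$ with $N'-N\to\infty$ and $p_{N'}\to F$ in the coordinates of $N$. Under either assumption on $\mu$, the smallest point $x_{N'}$ of $\PP^\mu_{N'}$ is tight in these coordinates. Take $u<v$ in $(\ell,r)$. By Lemma \ref{Lmon}(b),
$$
m_{N',u}(v)-m_{N,u}(v)\ge(N'-N)\,\E\big[(v-x_{N'})^{-1}\mid x_1\le u\big]\to\infty ,
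$$
contrary to Lemma \ref{Ltwo}.

Now assume (\ref{micro}). If $b_N\to b\in[-\infty,\infty]$ along a subsequence, then $x_1\to b$ in probability, so $b\le x^*$. For $v<x^*$ we have $1-F_N(v)\ge1-F_1(v)>0$, so $b\ge x^*$.
\end{proof}

Assume (\ref{micro}) from now on. Consider the changes of coordinates
$$
g_{N,N'}(x)=(a_{N'}x+b_{N'}-b_N)/a_N .
$$
For large $N$, as $N'$ increases from $N$, these move through the affine group in small steps, by (\ref{slow}). They eventually leave every compact set, since $b_{N'}\to\infty$ or $a_{N'}\to0$. Let $\Gamma$ be the set of increasing affine maps that are limits of $g_{N,N'}$ with $N'\ge N\to\infty$. Along such a sequence $p_{N'}$ converges, in the coordinates of $N$, to the image $gF$ of $F$.

For $g\in\Gamma$ we have $F\preceq gF$. Comparing quantiles gives
\begin{equation}\label{gx}
g(x)\ge x\qquad(\ell<x<r).
\end{equation}
Moreover, if $A$ and $B$ are closed intervals and each endpoint of $A$ is at most the corresponding endpoint of $B$, then
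\begin{equation}\label{lr}
F(B)\,gF(A)\le F(A)\,gF(B).
\end{equation}
Indeed this holds for $p_N$ and $p_{N'}$ because $\Lambda$ is nondecreasing, and it passes to the limit through slightly larger continuity intervals.

Call a sequence of sizes $N$ \emph{translating} if for each $t<0$ there are $N(t)\le N$, tending to infinity, such that $g_{N,N(t)}$ tends to the translation by $t$.

\begin{prop}\label{Pnorm}
If $r<\infty$, then $x^*<\infty$ and $(x^*-b_N)/a_N\to r$. If $r=\infty$, there is a translating sequence. If $r=\infty$ and $\ell=-\infty$, the full sequence is translating, and there are also $N(1)>N$ such that $g_{N,N(1)}$ tends to the translation by $1$.
\end{prop}

\begin{proof}
Let $r<\infty$, say $r=0$. Fix $u<v$ in $(\ell,0)$. Let $U$ be the set of maps $\alpha x+\tau$ with $|\log\alpha|\le\delta$ and $|\tau|\le\delta$, where $\delta$ is so small that $gF$ charges $(-\infty,u)$ for all $g\in U$. For $g\in\Gamma\cap U$, Lemma \ref{Ltwo} bounds $\Lambda$ on bounded sets. Thus $gF$ is absolutely continuous with respect to $F$, and $g(0)\le0$. With (\ref{gx}) this gives $g(x)=\alpha x$, $\alpha\le1$.

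Starting from a large $N_0$, let $N_{i+1}$ be the first $N>N_i$ with $g_{N_i,N}\notin U$. The limit points of $g_{N_i,N_{i+1}}$ lie in $\Gamma\cap\partial U$. Hence, uniformly for $N_i\le N\le N_{i+1}$,
\begin{equation}\label{geo}
\frac{a_{N_{i+1}}}{a_{N_i}}\to e^{-\delta},\qquad
e^{-\delta}-o(1)\le\frac{a_N}{a_{N_i}}\le1+o(1),\qquad
\frac{b_N-b_{N_i}}{a_{N_i}}\to0 .
\end{equation}
Summing over $i$ gives $x^*-b_N=o(a_N)$.

Let $r=\infty$, and arrange that $\ell<0$. By (\ref{gx}) the elements of $\Gamma$ have slope at least $1$, and those with $g(0)\le1$ lie in a compact set. This time let $N_{i+1}$ be the first $N>N_i$ with $b_N\ge b_{N_i}+a_{N_i}$. It exists because $F(1)<1$ forces $x^*>b_{N_i}+a_{N_i}$. The maps $g_{N_i,N}$ with $N_i\le N\le N_{i+1}$ stay in a compact set, since otherwise first exits from a large compact set would produce a distant $g\in\Gamma$ with $g(0)\le1$. Hence $b_{N_{i+1}}-b_{N_i}\sim a_{N_i}$. Also, for fixed $l$, we have $a_{N'}/a_N\ge1-o(1)$ whenever $N_i\le N\le N'\le N_{i+l}$.

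Suppose that for some $l$ we had $a_{N_{i+l}}\ge(1+1/l)a_{N_i}$ for all large $i$. Then $a_{N_i}$ would grow geometrically and $b_{N_i}=O(a_{N_i})$, contradicting (\ref{micro}). So for each $l$ there are arbitrarily large $i$ such that $a_N$ is constant on $[N_i,N_{i+l}]$ up to a factor $1+O(1/l)$. On this range $b_N$ advances by about $la_{N_i}$, in small steps. The right endpoints of such ranges, with $l\to\infty$, form a translating sequence.

If also $\ell=-\infty$, then by (\ref{gx}) $\Gamma$ consists of translations. So for each $l$, $a_N$ is asymptotically constant on all the ranges $[N_i,N_{i+l}]$, and the last assertion follows.
\end{proof}

\section{Soft edge scaling}\label{S4}

Near the edge, the weight has to be combined with the mean field of the distant points. Consider weights $\mu_N$, with $N\to\infty$ along some sequence, and write $M_N=M_{N,0}$ for the ensemble $\PP_N^{\mu_N}$. (A subscript $N$ on a weight is only an index.) We call the sequence \emph{admissible} if the following hold.
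\begin{enumerate}
\item[(A1)] The points converge in law to a sequence $\xi_1\ge\xi_2\ge\cdots$ in $[-\infty,\infty)$, with $\xi_1$ finite and $\PP(\xi_1<0)>0$.
\item[(A2)] There are $R_N\to\infty$ and a nonincreasing function $M$, zero on $[0,\infty)$, with $\int_{-R_N}^0|M_N-M|\,dy\to0$ and $\int M(y)(1+|y|)^{-3}dy<\infty$.
\item[(A3)] Define $\Phi_N$ on $|t|<R_N$, up to a constant, by
$$
\Phi_N'(t)=\int_{-R_N}^{-1}\frac{M_N(y)}{y^2}\,dy+\int_{-\infty}^{-R_N}\frac{M_N(y)}{(t-y)^2}\,dy .
$$
For a suitable choice of the constants, $\nu_N=e^{\beta\Phi_N}\mu_N$ converges vaguely to $e^{-\beta(\lambda t+\kappa t^2/2)}dt$, with $\lambda\in\R$ and $\kappa\ge0$.
\end{enumerate}
For an admissible sequence put
\begin{equation}\label{m}
m(z)=-\lambda-\kappa z+\int M(y)\Big(\frac1{(z-y)^2}-\frac{\one_{y<-1}}{y^2}\Big)dy .
\end{equation}
By dominated convergence, $m(\sigma)=-\kappa\sigma+o(\sigma)$ as $\sigma\to+\infty$.

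The next lemma is where regularity of the weight is extracted from (\ref{conv}).

\begin{lemma}\label{Ladm}
In the setting of Theorem \ref{T1} let $\ell<0$ and $r=\infty$, and let $\mu_N$ be $\mu$ in the coordinates of $N$. Then $F$ has a log-concave density $f$, and every translating sequence has an admissible subsequence. For every admissible subsequence,
\begin{equation}\label{tail}
\Big|\log f(s)-\beta\int_1^sm(\sigma)\,d\sigma\Big|\le\beta\log s+C\qquad(s\ge1).
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{Pnorm}, $\Gamma$ contains the translations by $t>0$. Thus (\ref{lr}) gives $F(A+t)F(A-t)\le F(A)^2$ for closed intervals $A$. The upper semicontinuous densities $x\mapsto F([x,x+\delta])/\delta$ are therefore log-concave. Their weak limit $F$ is nondegenerate, so it has a log-concave density $f$ \cite{Bo}, which is continuous and positive on $(\ell,\infty)$.

\emph{The counting function.} Take a translating sequence and work in the coordinates of $N$. For $T\ge1$ put
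$$
D=D_N^T=M_N-M_{N(-2T),-T}\ge0 .
$$
Note that $D=M_N$ on $[-T,\infty)$. We apply Lemma \ref{Ltwo} to the sizes $N(-2T)\le N$, with walls $-T$ and $0$ and with $v=1$. The three probabilities in that lemma tend to $F(T)$, $F(0)$ and $1-F(1+2T)$. Hence for fixed $T$
\begin{equation}\label{D2}
\limsup_N\int D(y)(1+|y|)^{-2}dy<\infty .
\end{equation}
So the functions $H_N(s)=\beta\int_1^sh$ have locally uniform limit points $H$ on $(0,\infty)$. By (\ref{two}), the oscillation of $\log f(s)-\log f(s+2T)-H(s)$ on $[1,3]$ is bounded independently of $T$. As $\log f(s+2T)$ is concave, it follows that $2H(2)-H(1)-H(3)\le C$. But
$$
2H_N(2)-H_N(1)-H_N(3)=\int\frac{2\beta D(y)\,dy}{(1-y)(2-y)(3-y)} .
$$
Therefore, with $C$ independent of $T$,
\begin{equation}\label{D3}
\limsup_N\int D(y)(1+|y|)^{-3}dy\le C .
\end{equation}
Since $D=M_N$ on $[-T,\infty)$, Helly's theorem gives (A2) along a subsequence. Compactness gives (A1).

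\emph{The effective weight.} Fix $L$ and take $T>2L$. Let $\epsilon$ denote any function on $[-L,L]$ whose supremum norm tends to $0$ as $N\to\infty$ and then $T\to\infty$. By Lemma \ref{Ltop}, on $[-L,L]$,
$$
p_{N(-2T)}(ds)=\mathrm{const}\cdot\exp\Big(\beta\int_0^sm_{N(-2T),-T}+\epsilon\Big)\,\mu_N(ds).
$$
From the definitions, $\Phi_N'(\sigma)-m_{N(-2T),-T}(\sigma)$ equals
$$
\int_{-T}^{-1}\frac{M_N}{y^2}\,dy+\int_{-\infty}^{-T}\frac{D\,dy}{(\sigma-y)^2}
-\int_{-R_N}^{-T}M_N\Big(\frac1{(\sigma-y)^2}-\frac1{y^2}\Big)dy .
$$
The last term is $\epsilon$, by (A2). The middle term is nonincreasing in $\sigma$, and its second derivative is $O(1/T)$ by (\ref{D3}). Thus
$$
\nu_N=\mathrm{const}\cdot e^{q+\epsilon}\,p_{N(-2T)}\qquad\text{on }[-L,L],
$$
where $q$ is a concave polynomial of degree at most $2$. By (\ref{D2}) its coefficients are bounded in $N$ for fixed $T$.

Normalize by $\nu_N([0,1])=1$. The $\nu_N$ then have locally bounded mass, and we pass to a subsequence with a vague limit. By the last display, this limit has a density $e^W$ with
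$$
W(s)=\lim_{T\to\infty}\big(\log f(s+2T)+q_T(s)\big)
$$
uniformly on $(-L,L)$, the $q_T$ being concave of degree at most $2$. Hence $W$ is concave. For the third difference with step $\delta$ we get
$$
\Delta_\delta^3W(s)=\lim_{x\to\infty}\Delta_\delta^3\log f(x),
$$
which does not depend on $s$. So all fourth differences of $W$ vanish, and $W$ is a polynomial of degree at most $3$. Being concave on $\R$, it has degree at most $2$. This is (A3).

Finally, $m_{N,0}(\sigma)-\Phi_N'(\sigma)\to m(\sigma)+\lambda+\kappa\sigma$ locally uniformly for $\sigma>0$. So (\ref{tail}) follows from (A3) and Lemma \ref{Ltop} with wall $0$.
\end{proof}

We next describe the limit of an arbitrary admissible sequence. The counting function of $\xi$ is again written $n$, and $K\le\infty$ is the number of finite $\xi_j$. Sums over $j$ run over the finite points.

\begin{lemma}\label{Lgibbs}
For an admissible sequence, almost surely $\sum_j(1+\xi_j^2)^{-1}<\infty$, and the limit
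\begin{equation}\label{S}
S(z)=-\lambda-\kappa z+\lim_{R=2^l\to\infty}\Big(\int_{-R}^\infty\frac{n(y)\,dy}{(z-y)^2}-\int_{-R}^{-1}\frac{M(y)}{y^2}\,dy\Big)
\end{equation}
exists off $(-\infty,\xi_1]$. For a real random variable $c_0$,
\begin{equation}\label{Ssum}
S(z)=c_0-\kappa z+\sum_j\Big(\frac1{z-\xi_j}-\frac1{\max(1,-\xi_j)}\Big).
\end{equation}
On each event $\{\xi_1<u\}$, $S(\ii)$ has all moments and $S(\sigma)-m(\sigma)=O(1/\sigma)$ in every $L^p$ as $\sigma\to+\infty$.

The function $S_k(z)=S(z)-\sum_{i\le k}(z-\xi_i)^{-1}$ is determined by $(\xi_j)_{j>k}$. Given $(\xi_j)_{j>k}$ and the event $K\ge k$, the $k$ largest points form the ensemble \eqref{ens} with weight
\begin{equation}\label{gibbs}
\one_{t>\xi_{k+1}}\exp\Big(\beta\int^tS_k\Big)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Since $n(y)\le\int_{y-1}^yn$, Lemma \ref{Lconc} with $u_0=0$ shows that $n(y)$ is tight. So $\xi$ is locally finite, and for compactly supported $\omega$ the bound of Lemma \ref{Lconc} passes to $\int\omega(n-M)$ on $\{\xi_1<u\}$. Truncations of $(1+|y|)^{-3}$ give $\sum_j(1+\xi_j^2)^{-1}<\infty$. The choice $d=R$ shows that $\int_{-2R}^{-R}(n-M)y^{-2}dy$ is $O(1/R)$ in $L^p$ on $\{\xi_1<u\}$. This gives (\ref{S}) and (\ref{Ssum}). The moment bounds follow in the same way from
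$$
S(z)-m(z)=\lim_R\int_{-R}^\infty\frac{n(y)-M(y)}{(z-y)^2}\,dy .
$$
Also $S_k$ is given by (\ref{S}) with $n$ replaced by $n_k=(n-k)_+$, the counting function of $(\xi_j)_{j>k}$.

At finite $N$, given $(x_j)_{j>k}$, the $k$ largest points have weight $w_N^\beta\nu_N$ on $|t|<R_N$, where
$$
w_N(t)\propto e^{-\Phi_N(t)}\prod_{k<j\le N}(t-x_j)_+ .
$$
Fix $L>1$. For $2L<R<R_N$ introduce
$$
w_N^R(t)\propto\exp\Big(-t\int_{-R}^{-1}\frac{M_N}{y^2}\,dy\Big)\prod_{j>k}\frac{(t-\max(x_j,-R))_+}{t+R} .
$$
On the event $x_{k+1}<L-1$ we normalize both functions to equal $1$ at $t=L$. The logarithmic derivative of $w_N/w_N^R$ is
$$
\int_{-\infty}^{-R}\frac{n_k-M_N}{(t-y)^2}\,dy+\int_{-R_N}^{-R}M_N\Big(\frac1{(t-y)^2}-\frac1{y^2}\Big)dy .
$$
Its norm in $L^1([-L,L])$ tends to $0$ in probability as $N\to\infty$ and then $R\to\infty$. For the first term this follows from Lemma \ref{Lconc} with $d=R$, from $|n-n_k|\le k$ and from tightness of $x_1$. For the second it follows from (A2). Now $w_N^R$ depends continuously on the points, and the number of its nontrivial factors is tight. So $w_N$ converges in law, uniformly on $[-L,L]$ and jointly with the points, to a function $w$. This function vanishes for $t\le\xi_{k+1}$ and satisfies $w'/w=S_k+\lambda+\kappa t$ for $t>\xi_{k+1}$.

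Let $0\le\psi\le\psi_0$ be continuous on $\R^k$, with $\psi_0$ positive exactly on $(-L,L)^k$. Put
$$
I_N(\psi)=\int\psi(t)\prod_{i<j}(t_i-t_j)_+^\beta\prod_iw_N(t_i)^\beta\nu_N(dt_i).
$$
For bounded continuous $\Theta$, depending on $(x_j)_{j>k}$ and vanishing unless $x_{k+1}<L-1$, we have
$$
\E[\Theta\,\psi(x_1,\dots,x_k)]=\E\big[\Theta\,\psi_0(x_1,\dots,x_k)\,I_N(\psi)/I_N(\psi_0)\big].
$$
The ratio is bounded, and by (A3) its numerator and denominator converge, the latter to a positive limit. So the identity holds for $\xi$. It says that on $(-L,L)^k$ the conditional law is proportional to the ensemble with weight (\ref{gibbs}). Let $L\to\infty$.
\end{proof}

Let $\chi$ be smooth, with $0\le\chi\le1$, equal to $1$ on $(-\infty,0]$ and to $0$ near $+\infty$. Let $\Psi$ be $\chi(\xi_1)$ times a polynomial in $S(z_0)$ and $\overline{S(z_0)}$, where $z_0\notin\R$. We write $\partial_i$ for the derivative in $\xi_i$ with $S_k$ held fixed, $k\ge i$. Thus $\partial_iS(z)=(z-\xi_i)^{-2}$.

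\begin{lemma}\label{Lloop}
The expectation $A_\Psi(z)$ of
$$
B(z)=\Psi\Big(S(z)^2+\Big(1-\frac2\beta\Big)S'(z)\Big)+\frac2\beta\sum_i\frac{\partial_i\Psi}{z-\xi_i}
$$
is a polynomial in $z$. As $\sigma\to+\infty$, the difference $A_\Psi(\sigma)-m(\sigma)^2\E\Psi$ is $O(1)$, and it is $o(1)$ if $\kappa=0$.
\end{lemma}

\begin{proof}
Put $\eta=|\Im z|$. From (\ref{Ssum}),
\begin{equation}\label{herg}
|S(z)|\le\frac{C(1+|z|^2)}\eta|S(\ii)|,\qquad
|S'(z)|\le\kappa+\sum_j\frac1{|z-\xi_j|^2}=\frac{|\Im S(z)|}\eta .
\end{equation}
Hence $\sum_i|\partial_i\Psi|$ is integrable, and $|B(z)|\le X(1+|z|)^4\eta^{-2}$ for an integrable random variable $X$.

Let $v$ be smooth with compact support in $(-L,L)$. Its flow preserves the event $n(-L)=k$. On this event, change variables by the flow in the conditional law (\ref{gibbs}) and differentiate at time $0$. This is legitimate since, given the other points, the resulting ratio of densities has bounded time derivatives. We find that
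\begin{equation}\label{ibp}
\sum_i\Big(\Psi\,\big(v'(\xi_i)+\beta v(\xi_i)S^{(i)}\big)+v(\xi_i)\,\partial_i\Psi\Big)
\end{equation}
has conditional mean zero, where $S^{(i)}$ is the constant term in the Laurent series of $S$ at $\xi_i$. On the other hand, the principal part of $B$ at $\xi_i$ is
$$
\frac2\beta\Big(\frac\Psi{(z-\xi_i)^2}+\frac{\beta\Psi S^{(i)}+\partial_i\Psi}{z-\xi_i}\Big).
$$
So (\ref{ibp}) is a constant multiple of $\lim_{\eta\downarrow0}\int v(x)\big(B(x-\ii\eta)-B(x+\ii\eta)\big)dx$. These integrals are bounded by $C_vX$ uniformly in $\eta\le1$, by the standard estimate for boundary values of analytic functions of polynomial growth \cite[Theorem 3.1.11]{Ho}.

We may therefore take expectations. The boundary values of $A_\Psi$ from the two half planes agree as distributions, so $A_\Psi$ is entire \cite[Theorem 3.1.12]{Ho}. On the circle $|z|=R$ we have $|z^2-R^2|=2R\eta$. The maximum principle applied to $(z^2-R^2)^2A_\Psi(z)$ then shows that $A_\Psi$ has polynomial growth, so it is a polynomial.

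Finally, as $\sigma\to+\infty$, Lemma \ref{Lgibbs} gives
$$
\E[\Psi S(\sigma)^2]=m(\sigma)^2\E\Psi+O\big((1+|m(\sigma)|)/\sigma\big).
$$
Moreover $\E[\Psi S'(\sigma)]\to-\kappa\E\Psi$, and the last term of $B$ has mean $O(1/\sigma)$.
\end{proof}

\begin{prop}\label{Pclass}
Consider an admissible sequence. If $\kappa>0$, then
\begin{equation}\label{Kfin}
\E[K;\,\xi_1<0]\le M(-\infty)<\infty .
\end{equation}
If $\kappa=0$, then $\xi$ has the law of an increasing affine image of $\mathrm{Airy}_\beta$.
\end{prop}

\begin{proof}
Taking $\Psi=\chi(\xi_1)$ in Lemma \ref{Lloop} gives a real polynomial $Q$ with $m(\sigma)^2=Q(\sigma)+O(1)$.

Let $\kappa>0$. Then $m(\sigma)=-\kappa\sigma+\mathrm{const}+O(1/\sigma)$. By (\ref{m}),
$$
O(1/\sigma)=\int M(y)\Big(\frac1{(\sigma-y)^2}-\frac1{(2\sigma-y)^2}\Big)dy\ge\frac{M(-\sigma)}{6\sigma}.
$$
So $M$ is bounded, and (\ref{Kfin}) follows from Fatou's lemma.

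Let $\kappa=0$. Then $m(\sigma)^2=Q(\sigma)+o(1)$, so $Q(z)=q_1z+q_0$ with $q_1\ge0$, and $A_\Psi=Q\,\E\Psi$ for all $\Psi$.

\emph{A moment bound.} Fix $z$ with $\eta=\Im z>0$, and put $Y=S(z)^2-Q(z)$. For an integer $p\ge1$ take $\Psi=\chi(\xi_1)^{2p}Y^{p-1}\overline Y^p$, and let $\rho=\|\chi(\xi_1)Y\|_{2p}$. By (\ref{herg}),
$$
|S'|\le\frac{|S|}\eta,\qquad\sum_i\frac{|\partial_iY|}{|z-\xi_i|}\le\frac{2|S|^2}{\eta^2},
$$
while $|S|^2\le|Y|+|Q|$. The identity $A_\Psi(z)=Q(z)\E\Psi$ and H\"older's inequality thus give
$$
\rho^2\le C_p\Big(\frac{\rho(\rho+|Q|)^{1/2}}\eta+\frac{\rho+|Q|}{\eta^2}+\frac{\rho\|\chi'\|_\infty}\eta\Big).
$$
Solving for $\rho$, and letting $\chi\uparrow1$ with $\|\chi'\|_\infty\to0$, we obtain
\begin{equation}\label{local}
\|S(z)^2-Q(z)\|_{2p}\le C_p\big(|Q(z)|^{1/2}\eta^{-1}+\eta^{-2}\big).
\end{equation}

Suppose $q_1=0$, so that $q_0\ge0$. By (\ref{local}), the distance from $S(\ii\eta)$ to $\{\pm\sqrt{q_0}\}$ has mean $O(1/\eta)$. So $\eta|\Im S(\ii\eta)|=\sum_j\eta^2/(\eta^2+\xi_j^2)$ has bounded mean, and $K<\infty$. But on $\{K=k\}$ the weight (\ref{gibbs}) is an exponential on all of $\R$, for which (\ref{ens}) cannot be normalized. Hence $q_1>0$. After an increasing affine change of variable, which preserves (\ref{gibbs}) and (\ref{local}), we may assume $Q(z)=z$.

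\emph{Location of the points.} For $R\ge1$ consider the polygonal path through $\ii$, $\ii R$, $-R+\ii R$ and $z_R=-R+\ii R^{-1/2}$. On it $\eta\ge|z|^{-1/2}$. Since $\Im S<0$, also $|S-\sqrt z|\ge\Im\sqrt z\ge(|z|/2)^{1/2}$. So on this path (\ref{local}) gives
\begin{equation}\label{sqrt}
\|S(z)+\sqrt z\|_{2p}\le C_p/\eta .
\end{equation}
Integrating (\ref{Ssum}) term by term gives a primitive $\mathcal L$ of $S$ in the upper half plane with $\Im\mathcal L(-R+\ii0)=\pi n(-R)$. By (\ref{sqrt}), $\Im\mathcal L(z_R)-\Im\mathcal L(\ii)=\frac23R^{3/2}+O(\log 2R)$ in $L^{2p}$.

For the remaining vertical segment, of length $\eta=R^{-1/2}$, apply to each pole the inequality
$$
0\le\int_0^\eta\Big(\frac d{d^2+y^2}-\frac d{d^2+\eta^2}\Big)dy\le\frac{C\eta^2}{d^2+\eta^2}\qquad(d>0).
$$
It gives $|\int_0^\eta\Re S(-R+\ii y)\,dy|\le C\eta|S(z_R)|$, which is $O(1)$ in $L^{2p}$. Therefore
$$
\big\|\pi n(-R)-\Im\mathcal L(\ii)-\tfrac23R^{3/2}\big\|_{2p}\le C_p\log2R .
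$$
The Borel--Cantelli lemma along $R=l^{2/3}$, $l\in\mathbb N$, shows that $\pi n(-R)=\frac23R^{3/2}+O(R^{1/4})$ almost surely. Applying the same lemma to (\ref{sqrt}) as well, we conclude that almost surely
\begin{equation}\label{rigid}
\xi_j+(3\pi j/2)^{2/3}\to0,\qquad S(\ii j)+\sqrt{\ii j}\to0\qquad(j\to\infty).
\end{equation}

\emph{Uniqueness.} Let $(\xi,S)$ and $(\tilde\xi,\tilde S)$ be independent and arise in this way from two admissible sequences. By (\ref{Ssum}) and (\ref{rigid}), for $\delta>0$,
$$
\tilde S(z-\delta)-S(z)=\sum_j\Big(\frac1{z-\tilde\xi_j-\delta}-\frac1{z-\xi_j}\Big).
$$
Indeed the two sides differ by a constant independent of $\delta$, and for $\delta=0$ both tend to $0$ along $z=\ii j$.

Let $E_k$ be the event that $\tilde\xi_j+\delta\ge\xi_j$ for all $j>k$. By (\ref{rigid}), $\PP(E_k)\to1$. On $E_k$, the weight (\ref{gibbs}) for $\tilde\xi+\delta$ is a nondecreasing multiple of that for $\xi$. Let $\phi$ be a bounded continuous nondecreasing function of finitely many coordinates. For large $k$, Lemma \ref{Lmon}(a) gives
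$$
\E\phi(\xi)\le\E\phi(\tilde\xi+\delta)+2\|\phi\|_\infty\PP(E_k^c).
$$
Let $k\to\infty$ and then $\delta\to0$. By symmetry, $\xi$ and $\tilde\xi$ have the same law.

To identify this law, note that the Gaussian weight satisfies (\ref{conv})--(\ref{micro}) and has $x^*=\infty$. By Proposition \ref{Pnorm} and Lemma \ref{Ladm} it gives an admissible sequence, whose limit is a translate of $\mathrm{Airy}_\beta$. This has infinitely many points, so $\kappa=0$ by (\ref{Kfin}).
\end{proof}

It remains to rule out $\kappa>0$, which describes finitely many points travelling ahead of the others. We show that such a cluster would attract a further point with ever increasing probability.

\begin{prop}\label{Psoft}
In the setting of Theorem \ref{T1}, if $r=\infty$ then alternative {\rm(i)} holds.
\end{prop}

\begin{proof}
Arrange that $\ell<0$. By Proposition \ref{Pnorm} and Lemma \ref{Ladm} there is an admissible subsequence. For each $R$ there is a $k$ with $\PP(K\ge k,\ \xi_{k+1}<-R)>0$, and then (\ref{gibbs}) gives $\PP(\xi_1<-R)>0$. So $\ell=-\infty$. Consequently the full sequence is translating, and each subsequence has an admissible subsequence.

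By (\ref{tail}), $s^{-2}\log f(s)\to-\beta\kappa/2$, so $\kappa$ is the same for all admissible subsequences. If $\kappa=0$ we are done by Proposition \ref{Pclass}, the affine map being fixed by $F$.

Suppose $\kappa>0$. Then $m(\sigma)=-\kappa\sigma+\mathrm{const}+(M(-\infty)+o(1))/\sigma$, so by (\ref{tail}) the density $f$ determines $M(-\infty)$ to within $2$. By (\ref{Kfin}) there is thus a single $k$ such that $\PP(K\le k)>0$ for all admissible subsequences. In the coordinates of $N$ define
$$
\mu_N^*=(5-x)_+^{\beta k}\mu_N,\qquad \pi_N=\PP_{N-k}^{\mu_N^*}(x_1>2).
$$
For large $N$ we have $0<\pi_N\le1$. Write $N'=N(1)$. Iterating the map $N\mapsto N'$, we find infinitely many $N$ with
\begin{equation}\label{lyap}
\pi_{N'}\le2\pi_N .
\end{equation}
Restrict to such $N$, and further so that the sequence of sizes $N'$ is admissible, with limit $\xi$. We work in the coordinates of $N$, and a star refers to the weight $\mu_N^*$.

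\emph{Step 1.} By (\ref{gibbs}) there is $1\le j\le k$ with $c=\PP(K=j,\ \xi_j>5)>0$. In the ensemble of size $N'$, given $x_1>\dots>x_j>5$, the other points have weight $\prod_{i\le j}(x_i-x)_+^\beta\mu_N$. The weight $\mu_N^*$ is a nonincreasing multiple of this one. So for every $R>0$, Lemma \ref{Lmon} gives
\begin{equation}\label{far}
F^*_{N-k}(-R)\ge F^*_{N'-k}(-R)\ge\PP_{N'}^{\mu_N}(x_j>5,\ x_{j+1}\le-R)\ge c-o(1).
\end{equation}

\emph{Step 2.} Let $h=m_{N',0}-m_{N,0}$. By Lemma \ref{Ltwo}, any limit point $H$ of $\beta\int_1^sh$ is concave and satisfies
$$
H(s)=\log f(s-1)-\log f(s)+O(\log s)\sim\beta\kappa s\qquad(s\to\infty).
$$
The last relation uses the concavity of $\log f$. Hence $\liminf_Nh(\sigma)\ge\kappa$ for all $\sigma>0$.

Now put $h^*=m^*_{N'-k,-R}-m^*_{N-k,-R}$. By (\ref{far}) and Lemma \ref{Lconc}, moving the walls from $-R$ to $0$ changes $h^*(\sigma)$ by $O(1/\sigma)$. By Lemma \ref{Lmon}(c), used $k$ times, the result is within $k/\sigma$ of $h(\sigma)$. Since $h^*$ is nonincreasing, it follows that $\liminf_Nh^*(2)\ge\kappa$.

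Let $\Lambda^*=G^*_{N'-k}/G^*_{N-k}$. Lemma \ref{Ltwo} with both walls at $-R$, together with (\ref{far}), gives $\Lambda^*(1-R)\ge c-o(1)$ and then
$$
\liminf_N\log\Lambda^*(2)\ge\beta\kappa(R+1)-2\beta\log(R+2)+3\log c .
$$
As $R$ is arbitrary, $\Lambda^*(2)\to\infty$. Since $\Lambda^*$ is nondecreasing,
\begin{equation}\label{gain}
p^*_{N'-k}((2,\infty))\big/\pi_N\to\infty .
\end{equation}

\emph{Step 3.} By Lemma \ref{Ltop} with wall $0$ and Lemma \ref{Lmon}(c), the ratio $G^*_{N'-k}/G_{N'}$ varies by a bounded factor on $[2,5]$. On this interval $p^*_{N'-k}$ is therefore comparable to a multiple of $(5-s)^{\beta k}p_{N'}(ds)$. Since $p_{N'}((4,9/2))$ has a positive limit,
$$
p^*_{N'-k}((4,\infty))\ge c'\,p^*_{N'-k}((2,\infty))
$$
for some $c'>0$. In the coordinates of $N$, the numbers $5$ and $2$ in the definition of $\pi_{N'}$ become $6+o(1)$ and $3+o(1)$. So Lemma \ref{Lmon}(a) gives $\pi_{N'}\ge p^*_{N'-k}((4,\infty))$. Now (\ref{gain}) contradicts (\ref{lyap}).
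\end{proof}

\section{Hard edge scaling}\label{S5}

We return to Theorem \ref{T1} in the case $r<\infty$. By Proposition \ref{Pnorm} we may take $x^*=b_N=r=0$, and then $a_N\to0$. Again $\mu_N$ denotes $\mu$ in the coordinates of $N$.

\begin{lemma}\label{Lhard}
In the coordinates of $N$, the mean of $\sum_j(1-x_j)^{-1}$ is bounded. The function $\mu([-x,0])$ is regularly varying as $x\downarrow0$, with an index $\gamma+1\in(0,\infty)$.
\end{lemma}

\begin{proof}
Fix $u\in(\ell,0)$. In the original coordinates let $e_N=m_{N,ua_N}(0)$. Apply Lemma \ref{Ltwo} to the sizes $N_i$, $N_{i+1}$ of (\ref{geo}), in the coordinates of $N_i$ and with $v=ue^{-2\delta}$. It gives $e_{N_{i+1}}-e_{N_i}\le C/a_{N_i}$. Summing, $e_{N_i}\le C/a_{N_i}$. For large $i$ and $N_i\le N\le N_{i+1}$ we have $e_N\le e_{N_{i+2}}$ by Lemma \ref{Lmon}. Thus, in the coordinates of $N$,
\begin{equation}\label{force}
m_{N,u}(0)\le C_u .
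\end{equation}
By Lemma \ref{Lconc}, $m_{N,0}(1)$ is also bounded, which is the first assertion.

Let $\bar F(x)=F([-x,0])$. The set $\Gamma$ contains $x\mapsto\alpha x$ for every $\alpha\in(0,1)$, so (\ref{lr}) gives $\bar F(\alpha x)\bar F(x/\alpha)\le\bar F(x)^2$. Hence $\log\bar F(e^{-t})$ is finite, concave, nonincreasing and nonconstant. It follows that $F$ is continuous, and that $\bar F(\alpha x)/\bar F(x)\to\alpha^\rho$ as $x\downarrow0$, for some $\rho\in(0,\infty]$.

Given $\theta>0$, choose $u<0$ with $F(u)>e^{-\theta}$. By Lemma \ref{Ltop} and (\ref{force}), for all small $\epsilon$ and large $N$ the function $G_N$ varies by a factor at most $e^{2\theta}$ on $[-\epsilon,0]$. As $x\downarrow0$ we can choose $N=N(x)$ with $x/a_N\to\epsilon$, by (\ref{slow}). So the upper and lower limits of $\mu([-\alpha x,0])/\mu([-x,0])$ are within a factor $e^{2\theta}$ of the positive number $\bar F(\alpha\epsilon)/\bar F(\epsilon)$. Letting $\epsilon\to0$ and then $\theta\to0$ shows that the limit exists and equals $\alpha^\rho$. As it is positive, $\rho<\infty$.
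\end{proof}

\begin{prop}\label{Phard}
In the setting of Theorem \ref{T1}, if $r<\infty$ then alternative {\rm(ii)} holds.
\end{prop}

\begin{proof}
Normalize by $\mu_N([-1,0])=1$. Then $\mu_N$ converges vaguely to $(\gamma+1)|t|^\gamma dt$ on $t\le0$. By Potter's bounds \cite{BGT} and the finiteness of $\mu$, we have $\mu_N([-x,0])\le C(1+x)^{\gamma+2}$ for all $x$. So for fixed $k$ and $\epsilon>0$, the ensemble of size $k$ with weight $e^{\beta\epsilon t}\mu_N$ converges to a Laguerre ensemble.

On the event $\sum_{j>k}(1-x_j)^{-1}>\epsilon$, the conditional weight of the $k$ largest points is a nondecreasing multiple of $e^{\beta\epsilon t}\mu_N$. For the Laguerre ensemble of size $k$, the sum $\sum_j(1-x_j)^{-1}$ tends to infinity in probability with $k$, because each $x_j$ tends to $0$. Lemmas \ref{Lmon}(a) and \ref{Lhard} therefore imply
$$
\lim_{k\to\infty}\limsup_N\PP\Big(\sum_{j>k}\frac1{1-x_j}>\epsilon\Big)=0 .
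$$

Pass to a subsequence along which the points converge to $\xi$. By the last display, $\sum_j(\sigma-x_j)^{-1}$ converges jointly with them to $S(\sigma)=\sum_j(\sigma-\xi_j)^{-1}$ for $\sigma>0$. Likewise the products $\prod_{j>k}(t-x_j)_+/(1-x_j)$ converge locally uniformly. Since $\xi_1<0$ almost surely, the final paragraph of the proof of Lemma \ref{Lgibbs} applies. Given $(\xi_j)_{j>k}$ and $K\ge k$, the $k$ largest points thus have weight
\begin{equation}\label{hgibbs}
\one_{t<0}\,|t|^\gamma\prod_{j>k}\Big(\frac{(t-\xi_j)_+}{1-\xi_j}\Big)^\beta dt .
\end{equation}
On $\{K=k\}$ this ensemble cannot be normalized, so $K=\infty$. With $m(\sigma)=\E S(\sigma)$, Lemma \ref{Lconc} gives
\begin{equation}\label{hconc}
\|S(\sigma)-m(\sigma)\|_p\le C_p/\sigma .
\end{equation}

Let $v$ be smooth and compactly supported, with $v(0)=0$. As in (\ref{ibp}),
$$
\E\Big[\sum_i\Big(v'(\xi_i)+\gamma\frac{v(\xi_i)}{\xi_i}\Big)+\frac\beta2\sum_{i\ne j}\frac{v(\xi_i)-v(\xi_j)}{\xi_i-\xi_j}\Big]=0 .
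$$
On $x\le0$ take $v(x)=x/(\sigma-x)-x/(1-x)$, cut off smoothly on the scale $R$. Uniformly in $R$, its divided differences are at most $C(1-x)^{-1}(1-y)^{-1}$ in modulus. So we may let $R\to\infty$, and we find that
$$
\E\Big[\frac\beta2\sigma S(\sigma)^2+\gamma S(\sigma)+\Big(1-\frac\beta2\Big)\sum_j\frac\sigma{(\sigma-\xi_j)^2}\Big]
$$
is independent of $\sigma$. The last sum is at most $S(\sigma)$, and $m(\sigma)\to0$. With (\ref{hconc}) this gives
$$
\sigma m(\sigma)^2=c^2+O(m(\sigma)+1/\sigma)
$$
for some $c\ge0$. If $c=0$, then $\sigma m(\sigma)$ is bounded, contradicting $K=\infty$. So $c>0$. By (\ref{hconc}), the Borel--Cantelli lemma and the monotonicity of $S$, we have $S(\sigma)\sim c\sigma^{-1/2}$ almost surely. Karamata's Tauberian theorem for Stieltjes transforms \cite[Theorem 1.7.4]{BGT} now gives $n(-R)\sim(2c/\pi)R^{1/2}$. After a deterministic dilation, which preserves (\ref{hgibbs}), we have $\xi_j\sim-j^2$.

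Let $\xi$ and $\tilde\xi$ be two independent sequences of this kind with the same $\gamma$, and let $0<\delta<1$. The sequence $(1-\delta)\tilde\xi$ also satisfies (\ref{hgibbs}), and $(1-\delta)\tilde\xi_j\ge\xi_j$ for all large $j$. The uniqueness argument in Proposition \ref{Pclass} then shows that $\xi$ and $\tilde\xi$ have the same law. The Laguerre weight with exponent $\gamma$ satisfies the assumptions of this section. So every subsequential limit is a dilation of $\mathrm{Bessel}_{\beta,\gamma}$, and the dilation is fixed by $F$.
\end{proof}

Lemma \ref{Lmicro} and Propositions \ref{Psoft} and \ref{Phard} together prove Theorem \ref{T1}.

\section{Existence of limits}\label{S6}

For log-concave weights, convexity takes the place of the comparison between different sizes.

\begin{proof}[Proof of Theorem \ref{T2}]
We first check that $x_1\to x^*$ in probability. Otherwise $F_N(u)\ge c>0$ for all $N$ and some $u<x^*$. Take $u<s<s'<x^*$. As $G_N$ is nondecreasing, $G_N(s)\ge c/\mu(\R)$ and $G_N(s')\le1/\mu((s',\infty))$. So $m_{N,u}(s')$ is bounded, by Lemma \ref{Ltop}. This is impossible if the support is bounded below. If it is not, there are $\epsilon>0$ and $u'\le u$ with $V'\le-\epsilon$ on $(-\infty,u']$. By Lemma \ref{Lmon}(a), the ensemble with wall $u$ then dominates the Laguerre ensemble with weight $e^{\epsilon x}\one_{x\le u'}$. Each point of the latter tends to $u'$, so again $m_{N,u}(s')\to\infty$.

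Now use the coordinates of $N$, and write $V_N(t)=V(b_N+a_Nt)$. The density (\ref{ens}) is log-concave, so by Pr\'ekopa's theorem the density $f_N$ of $x_1$ is log-concave (see \cite{BKM}). It has mean $0$ and variance $1$. Along a subsequence of any given sequence, $f_N$ therefore converges to a density of the same kind. The convergence is uniform on some interval $[\delta,3\delta]$, $\delta>0$, on which the limit is positive. Also $F_N(0)$ is bounded below, so $b_N\to x^*$. By Lemma \ref{Ltop},
$$
-V_N(t)+\beta\int_\delta^tm_{N,0}
$$
has bounded oscillation on $[\delta,3\delta]$. Both terms are concave, so each has a bounded second difference there.

For the second term this says that $\int M_N(1+|y|)^{-3}dy$ is bounded, which gives (A2) along a subsequence. For the first it says that $V_N''(t_N)\le C$ for some $t_N\in[\delta,3\delta]$. By (\ref{vm}), along a subsequence $V_N''$ converges locally uniformly on $\R$ to a nonnegative constant. The same is true of $-\Phi_N''(t)=2\int_{-\infty}^{-R_N}M_N(t-y)^{-3}dy$. Since $m_{N,0}-\Phi_N'$ is bounded on $[\delta,3\delta]$, the function $\beta\Phi_N-V_N$ has bounded oscillation there too. So a further subsequence is admissible, and the densities of $\nu_N$ converge locally uniformly.

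Suppose $\kappa>0$. By (\ref{Kfin}), $\PP(K=k)>0$ for some $k$. Given all the other points, $x_{k+1}$ has a log-concave density $\varrho_N$. On compact sets it is proportional to $w_N(t)^\beta\prod_{i\le k}(x_i-t)_+^\beta\,d\nu_N/dt$, with $w_N$ as in the proof of Lemma \ref{Lgibbs} for the index $k+1$. On $\{K=k\}$ the limit of this expression has the form $e^{c_1t-\beta\kappa t^2/2}\prod_{i\le k}(\xi_i-t)_+^\beta$. So for a large fixed $L$ the event
$$
E_N=\{\varrho_N(-L)>e\,\varrho_N(-L-1)>0\}
$$
satisfies $\liminf_N\PP(E_N,\ x_{k+1}<-R)\ge\frac12\PP(K=k)$ for every $R$. But $E_N$ is determined by the other points, and on it log-concavity gives $\int_{-\infty}^{-R}\varrho_N\le e^{L+1-R}$. For large $R$ this is a contradiction.

Hence $\kappa=0$, and Proposition \ref{Pclass} applies. The affine map is fixed by the mean and variance of $\xi_1$, so the full sequence converges.
\end{proof}

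We end with two examples concerning the assumptions of Theorem \ref{T1}.

Without (\ref{slow}), any law is a limit, for any $\beta$. Let $Y$ be a real random variable. Put $B_1=10$ and $B_k=B_{k-1}^{k^3}$, and let $\rho_k$ be the law of $B_k+\max(-k,\min(Y,k))$. Take
$$
\mu=\sum_{k\ge1}B_k^{-\beta(k-3/2)}\rho_k .
$$
If the $i$th smallest point lies in the $k$th block, its mass and its interaction with the smaller points contribute at most $2^{\beta(i-1)}B_k^{\beta(i-k+1/2)}$ to $Z_N$. One point in each of the first $N$ blocks gives $Z_N\ge B_N^{\beta/2-o(1)}$. Summing the upper bounds over $k$, the configurations in which $x_1$ is not in block $N$, or $x_2$ is not in an earlier block, contribute only $B_N^{o(1)}$. For the remaining configurations, $\prod_{j\ge2}(x-x_j)^\beta$ varies by a factor $1+o(1)$ as $x$ ranges over block $N$. Hence $x_1-B_N$ converges in law to $Y$.

Without (\ref{micro}), the new points may all escape to $-\infty$. Let $\beta=2$, and let $\mu$ be a unit mass at $0$ plus $e^{-\log^2|x|}dx$ on $x<0$. Then $\PP_N^\mu(x_1=0)=k_N/(1+k_N)$, where $k_N$ is the sum of the squares at $0$ of the first $N$ orthonormal polynomials of the continuous part. The moment problem for that part is indeterminate, so $k_N$ is bounded. By Lemma \ref{Lmon}(b), $x_1$ converges in law with $a_N=1$ and $b_N=0$. The limit has an atom of mass strictly between $0$ and $1$, so it is neither a soft edge nor a hard edge law.

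\end{document}
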